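\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sE}{\mathsf E}
\newcommand{\Hb}{\mathrm{Hilb}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
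\title{Relations in the Cohomology Rings of\\ Higgs Moduli Spaces of Arbitrary Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a presentation of the cohomology ring of the moduli space of stable Higgs bundles of arbitrary rank and coprime degree, and of its parabolic analogues. The case of rank two is due to Hausel and Thaddeus. The basic relations state that certain rational functions, formed from fractional powers of the Chern polynomial of the universal bundle, are polynomials. All other relations arise from these by multiplication and by one explicit differential operator. The proof identifies the cohomology with a coherent cohomology group on the Hilbert scheme of points in the plane.
\end{abstract}

\tableofcontents

\section{Introduction}
By a theorem of Atiyah and Bott \cite{AB}, the cohomology of the moduli space of stable bundles of coprime rank $n$ and degree $d$ on a compact Riemann surface $\Sigma$ of genus $g$ is generated by the K\"unneth components of the Chern classes of a universal bundle. This is Kirwan surjectivity for the gauge group. The kernel was determined by Kirwan \cite{Kir} for $n=2$ and by Earl--Kirwan \cite{EK} for all $n$. For the moduli space $M_{n,d}$ of stable Higgs bundles, the same classes still generate \cite{HT04,Mar}, but they satisfy fewer relations.

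\begin{example}\label{ex intro}
Let $n=g=2$, and let $\alpha,\beta,\gamma$ be Newstead's classes of degrees $2,4,6$. On the moduli space of bundles, $\alpha^2+\beta=0$ and $\alpha\beta+\gamma=0$. On $M_{2,1}$ the second relation persists, whereas $\alpha^2$ and $\beta$ are linearly independent \cite{HT03}.
\end{example}

Hausel and Thaddeus \cite{HT03} found all relations for $n=2$. To our knowledge, no presentation was known for any $n\geq3$ and $g\geq 2$; compare the discussion in \cite{Mel25}. We solve this problem in every rank.

All cohomology has complex coefficients. Let $\omega\in H^2(\Sigma)$ be the orientation class and $\gamma_1,\dots,\gamma_{2g}$ a symplectic basis of $H^1(\Sigma)$ with $\gamma_{s+g}\gamma_s=\omega$. Write the Chern roots of the universal bundle formally as
\[\xi_j=x_j+\sum\nolimits_s\eta_{s,j}\gamma_s+d_j\omega,\qquad j=1,\dots,n,\]
with even variables $x_j,d_j$ and odd variables $\eta_{s,j}$. The K\"unneth components of the elementary symmetric polynomials in the $\xi_j$ generate a free graded commutative algebra $\cH$. Put $\mathbf c(t)=\prod(t+\xi_j)$, $c(t)=\prod(t+x_j)$, $\kappa=2g-2$, and
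\begin{align}
R_{b,m,r}(t)&=c(t)^m\left(\int_\Sigma\Big(\frac{\mathbf c(t)}{c(t)}\Big)^{1/b}\right)^{r}\ \in\ \cH((t^{-1})),\label{eq R}\\
\sF&=\sum_j\Big(\partial_{x_j}\partial_{d_j}+\sum_{s\le g}\partial_{\eta_{s,j}}\partial_{\eta_{s+g,j}}\Big)-\kappa\sum_{i<j}\frac{\partial_{d_i}-\partial_{d_j}}{x_i-x_j}.\label{eq F}
\end{align}
The root is defined by the binomial series, which terminates. Odd derivatives act from the left.

\begin{theorem*}
The operator $\sF$ preserves $\cH$. Let $\cR$ be the smallest $\sF$-stable ideal that contains the coefficients of all negative powers of $t$ in $R_{b,m,r}(t)$, for all integers $b,m,r$ with
\[2\le b\le n,\qquad r\ge0,\qquad bm-r\ge(b^2-1)(g-1).\]
If $\gcd(n,d)=1$, the Kirwan map induces a ring isomorphism
\[\cH\big/\big(\cR+({\textstyle\sum} x_j,\ {\textstyle\sum} d_j-d)\big)\ \cong\ H^*(M_{n,d}).\]
\end{theorem*}

Theorem \ref{thm presentation} gives the corresponding result with any number of punctures and any flag types.

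The moduli space is not compact, so relations cannot be detected by intersection numbers. One step of our argument resembles the mechanism in Casselmann's proof of basic Kirwan surjectivity \cite{Cas}. She avoids the norm square of the moment map by working with one circle at a time. Each step is governed by a Thom--Gysin sequence and an Euler class, and the kernel for a circle is read off from the critical sets, as in Tolman--Weitsman \cite{TW}. We apply a Gysin sequence to the extensions between the summands of a reducible local system. It shows that every relation, when evaluated on a direct sum, is divisible by an Euler class. This condition alone does not characterize the relations. We show that its defect is asymptotically negligible as punctures are added, whereas a single missing relation would produce a defect that is not. Auxiliary punctures with trivial monodromy were used for another purpose in \cite{Mel19}.

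The defect is measured on the Hilbert scheme of $\C^2$, using Haiman's results \cite{Hai}. The vector bundles involved occur, through their Euler characteristics, in the work of Chuang, Diaconescu, Donagi, Pan and Pantev \cite{CDP,CDDP} on the generating series of \cite{HLRV}; see also \cite{Mel25}. We use Mellit's computation of the Betti numbers \cite{Mel20}. The graded dimension of the pure subring was recently determined by Schiffmann--Vasserot \cite{SV}, which we do not use. Hamiltonian vector fields on the plane were made to act on the cohomology of Higgs moduli spaces by Hausel--Mellit--Minets--Schiffmann \cite{HMMS}, and $\sF$ is modeled on their lowering operator. For Jacobians, such operators go back to Polishchuk \cite{Pol}.

Section \ref{sec char} introduces character varieties and proves the divisibility property. Section \ref{sec hilb} realizes $\cH$ as a local cohomology group on the Hilbert scheme. The two sides are compared in Section \ref{sec main}, and Section \ref{sec ex} gives examples. In Section \ref{sec kernel}, we derive the explicit relations.

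\section{Character Varieties}\label{sec char}
\subsection{Preliminaries}
Remove $k\ge1$ points from $\Sigma$. From now on $\kappa=2g-2+k$ and $G=GL_n(\C)$. Fix semisimple conjugacy classes $\mathcal C_1,\dots,\mathcal C_k$ whose eigenvalue multiplicities are given by partitions $\mu=(\mu^1,\dots,\mu^k)$. We assume that they are \emph{generic}: the product of all eigenvalues is $1$, and for $0<n'<n$ no product of $n'$ eigenvalues from each class is $1$. Set
\[Y=\Big\{(A_s,B_s,X_i)\in G^{2g}\times\prod\mathcal C_i\ \Big|\ \prod[A_s,B_s]\prod X_i=1\Big\},\qquad M=Y/G.\]
All these representations are irreducible, $PGL_n$ acts freely, and $M$ is smooth \cite{HLRV}. We call $M$ \emph{unitary} if the eigenvalues have modulus one. Nonabelian Hodge theory then identifies $M$ with a moduli space of stable strongly parabolic Higgs bundles \cite{Sim}. For $k=1$ and $\mathcal C_1=\{e^{2\pi id/n}\}$, this space is $M_{n,d}$.

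Let $\tilde H_\lambda$ be the modified Macdonald polynomials, and let $a,l$ run over the arm and leg lengths of the boxes of $\lambda$. Following \cite{HLRV}, define
\[\Omega=\sum_\lambda\prod_{a,l}\frac{(z^{2a+1}-w^{2l+1})^{2g}}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\prod_{i=1}^k\tilde H_\lambda(\mathbf X_i;z^2,w^2).\]
Let $\mathbb H_n(z,w)$ be the part of $(z^2-1)(1-w^2)\operatorname{Log}\Omega$ of degree $n$ in each alphabet $\mathbf X_i$, where $\operatorname{Log}$ is the plethystic logarithm.

\begin{theorem}[Mellit \cite{Mel20}]\label{thm Mellit}
We have $\dim H^*(M)=\langle\mathbb H_n(-1,1),\prod_ih_{\mu^i}(\mathbf X_i)\rangle$, where the bracket is the Hall pairing.
\end{theorem}

\subsection{Tautological Classes}
In this subsection $k=0$ is allowed. Put $B=\C^n/\fS_n$ and $q_j=(x_1^{j+1}+\dots+x_n^{j+1})/(j+1)$, so that $\cO(B)=\C[q_0,\dots,q_{n-1}]$. Take the tensor product over $\cO(B)$ of the $k$ rings $\C[x_{i1},\dots,x_{in}]$. Adjoin freely even variables $\alpha_j$ and odd variables $\psi_{s,j}$, for $0\le j<n$ and $1\le s\le2g$. We call the result $\cH=\cH_{n,k}$. The degrees of $x_{ij},\psi_{s,j},\alpha_j$ are $2,2j+1,2j$.

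The assignment $q_j\mapsto q_j+\sum\psi_{s,j}\gamma_s+\alpha_j\omega$, $j<n$, defines a ring homomorphism
\[\cO(B)\to\cH\otimes H^*(\Sigma),\qquad F\mapsto\mathbf F=F+\sum\psi_s(F)\gamma_s+\alpha(F)\omega.\]
With subscripts denoting derivatives in the $q_j$, Taylor's formula gives
\begin{equation}\label{eq Taylor}
\psi_s(F)=\sum_jF_j\psi_{s,j},\qquad\alpha(F)=\sum_jF_j\alpha_j+\sum_{s\le g}\sum_{j,l}F_{jl}\psi_{s,j}\psi_{s+g,l}.
\end{equation}

Let $n=n'+n''$ with $n',n''>0$, and let $J$ be a $k$-tuple of $n'$-element subsets of $\{1,\dots,n\}$. Define $\nabla_J:\cH_{n,k}\to\cH_{n',k}\otimes\cH_{n'',k}$ by $\mathbf q_j\mapsto\mathbf q_j'+\mathbf q_j''$ and by distributing the $x_{ij}$ according to $J$. We write $e=\prod(x'_j-x''_l)$ for the resultant and $\Delta$ for the Vandermonde determinant.

Splitting down to rank one gives, for each $w\in\fS_n^k$, the expression in Chern roots $\mathbf F\mapsto F(\xi_1,\dots,\xi_n)$, $x_{ij}\mapsto x_{w_i(j)}$. These maps are jointly injective, because $\cH$ is free over $\cO(B)$ and $\C^n\to B$ is generically \'etale. We apply formula \eqref{eq F} for each $w$ separately. We also need the derivation $D=\sum\partial_{x_j}$ of $\cH$, and the automorphisms $\tau_{ij}$ that send each $\alpha_r$ to $\alpha_r+x_{ij}^r$ and fix the other generators.

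\subsection{The Kirwan Map}
Let $\zeta=(\zeta_{ij})\in\C^{kn}$ have sum $d\in\Z$, with $\zeta_{ij}-\zeta_{ij'}\notin\Z\setminus\{0\}$. Let $Y_\zeta$ be the space of solutions of $\prod[A_s,B_s]\prod X_i=1$ with scalar centralizer, together with complete $X_i$-invariant flags on whose graded lines $L_{ij}$ the matrix $X_i$ acts by $\exp(2\pi i\zeta_{ij})$. At a tuple with scalar centralizer, the product map to $SL_n$ is a submersion even for fixed conjugacy classes; this is the tangent computation of \cite[Theorem~2.1.5]{HLRV}. Hence, for fixed $d$, the $Y_\zeta$ are the fibers of a submersion of manifolds.

The logarithms of the $X_i$ prescribed by $\zeta$ extend the universal local system over the punctures. This gives a $G$-equivariant topological vector bundle $\sE$ on $Y_\zeta\times\Sigma$, continuous in $\zeta$. We orient the loops so that its degree is $d$. We obtain
\[\rho_\zeta:\cH\to H_G^*(Y_\zeta),\qquad\mathbf F\mapsto F(\sE),\quad x_{ij}\mapsto c_1(L_{ij}).\]

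For $M$ of type $\mu$, choose $\zeta$ so that equal eigenvalues are adjacent, and let $\fS_\mu\subset\fS_n^k$ be the Young subgroup. Using the eigenbundles of the $X_i$, the same formulas define $\cH^{\fS_\mu}\to H_G^*(Y)=H^*(M)\otimes\C[q_0]$. Setting $q_0=0$ gives the \emph{Kirwan map} $\rho:\cH^{\fS_\mu}\to H^*(M)$.

\begin{theorem}\label{thm gen}
If $M$ is unitary, the Kirwan map is surjective.
\end{theorem}
This is Markman's theorem \cite{Mar} for $M_{n,d}$. For complete flags see \cite{LL}, and for general flags \cite[Theorem~4.1]{Mel25}.

There is a dense Zariski open set of generic tuples of distinct eigenvalues over which the family is topologically locally trivial. We call $\zeta$ \emph{general} if its eigenvalues lie in this set. The general $\zeta$ of sum $d$ form a connected dense set, which contains real points. So
\[K_d=K_d(n,k):=\ker\rho_\zeta\]
does not depend on the general $\zeta$, and $\cH/K_d\cong H^*_G(Y_\zeta)$ by Theorem \ref{thm gen}.

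\begin{lemma}\label{lem K}
\begin{enumerate}[(i)]
\item $K_d\subset\ker\rho_\zeta$ for every $\zeta$ of sum $d$.
\item $\tau_{ij}K_{d+1}=K_d$ and $DK_d\subset K_d$.
\item The map $f\mapsto\sum_{w\in\fS_n}w(f/\Delta)$, taken in the variables of the last puncture, sends $K_d(n,k+1)$ to $K_d(n,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
A homology class in a finite-dimensional approximation of the Borel construction of $Y_\zeta$ has compact support. Since the family is a submersion, the class can be moved to all nearby fibers, among them general ones. This proves (i).

Raising $\zeta_{ij}$ by one adds $\operatorname{ch}(L_{ij})\omega$ to $\operatorname{ch}\sE$, and so replaces $\rho_\zeta$ by $\rho_\zeta\tau_{ij}$. The center of $G$ acts trivially on $Y_\zeta$ and with weight one on $\sE$ and $L_{ij}$. Pullback along $G\times\C^*\to G$ therefore sends $\rho_\zeta(f)$ to $\rho_\zeta(\exp(tD)f)$. This proves (ii).

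For (iii), apply (i) to $(\zeta,0)$ with $\zeta$ general. Restrict to the locus $X_{k+1}=1$, which is the product of $Y_\zeta$ with a flag manifold, and integrate over the latter.
\end{proof}

\begin{proposition}\label{prop Euler}
Let $k\ge3$ and $f\in K_0(n,k)$. For all $n',n'',J$ and all $m\in\Z$, the class $\nabla_Jf$ is divisible by $e^\kappa$ in $(\cH_{n',k}/K_m)\otimes(\cH_{n'',k}/K_{-m})$.
\end{proposition}
\begin{proof}
Choose general $\zeta',\zeta''$ of sums $m,-m$ that have no common eigenvalue at any puncture, and merge them into $\zeta$ according to $J$. The fundamental group of the punctured surface is free of rank $\kappa+1$. So the block upper triangular representations form the equivariant bundle $\operatorname{Hom}(\C^{n''},\C^{n'})^{\kappa+1}$ over $Y_{\zeta'}\times Y_{\zeta''}$. The diagonal blocks are irreducible and not isomorphic. Hence the split extensions form a subbundle isomorphic to $\operatorname{Hom}(\C^{n''},\C^{n'})$, and the quotient bundle has Euler class $e^\kappa$.

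A nonsplit extension has scalar centralizer, so the complement of the subbundle maps to $Y_\zeta$. On it, $\sE$ is an extension of $\sE''$ by $\sE'$. By Lemma \ref{lem K}(i), $\nabla_Jf$ vanishes on this complement. The Gysin sequence gives the claim.
\end{proof}

\section{Local Cohomology on the Hilbert Scheme}\label{sec hilb}
\subsection{Preliminaries}
In this section $k\ge0$. The Hilbert scheme $\Hb_n$ of $n$ points in the $(x,y)$-plane is smooth and symplectic. The Hilbert--Chow map $\pi:\Hb_n\to\Sym^n\C^2$ is projective, and its fiber over a cycle with $r$ distinct points is irreducible of dimension $n-r$ \cite{Bri}. The center of mass $(\bar x,\bar y)$ gives a splitting $\Hb_n=X\times\C^2$. Set $X_0=\pi(X)$ and $Z=\pi^{-1}(0)$.

By \cite{Hai}, the Procesi bundle $\cP$ is a locally free quotient algebra of $\cO[x_1,y_1,\dots,x_n,y_n]$ whose fibers are regular representations of $\fS_n$. Its sign part is the ample line bundle $\cO(1)$, the determinant of the tautological bundle. The resulting pairing $\cP\otimes\cP\to\cO(1)$ is perfect. The fiber at the monomial ideal of shape $\lambda$ has bigraded Frobenius character $\tilde H_\lambda$.

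We use two standard facts about a locally free sheaf $\cF$; see \cite{Har}. First, on a smooth variety, its local cohomology along a closed set of codimension at least $p$ vanishes in degrees below $p$. In degree $p$ it is the space of sections of the local cohomology sheaf. Second, $H^{n-1}(X,\cF)$ is finite-dimensional and dual to $H_Z^{n-1}(X,\cF^\vee)$, since $X$ has dimension $2n-2$ and trivial canonical bundle.

\begin{definition}
With $\Omega^\bullet=\bigoplus_p\Omega^p_{\Hb_n}$, set
\[\cE=\cE_{n,k}=\cO(1-g)\otimes(\Omega^\bullet)^{\otimes g}\otimes(\cP^\vee)^{\otimes k},\qquad Q=Q_{n,k}=H^{n-1}(X,\cE).\]
\end{definition}

The group $\fS_n^k$ and the polynomial vector fields on the plane act on $\cE$. In particular, $\cE$ is pulled back from $X$. We write $x_{ij},y_{ij}$ for the action of $x_j,y_j$ on the $i$-th factor $\cP^\vee$. On the locus of disjoint subschemes, the union map from $\Hb_{n'}\times\Hb_{n''}$ to $\Hb_n$ is \'etale, and $\cE_{n,k}$ pulls back to
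\begin{equation}\label{eq fact}
\bigoplus\nolimits_J\cE_{n',k}\boxtimes\cE_{n'',k}=\operatorname{Ind}_{\fS_{n'}^k\times\fS_{n''}^k}^{\fS_n^k}\cE_{n',k}\boxtimes\cE_{n'',k}.
\end{equation}
Give $\Omega^p$ parity $p$ and $\cO(1)$ parity $n$. Then \eqref{eq fact} is compatible with permutations of the factors under the Koszul sign rule.

\subsection{The Tautological Algebra as Local Cohomology}
Let $U\subset\Hb_n$ be the open set of ideals $(p(x),\,y-\sum_{j<n}u_jx^j)$ with $p$ monic of degree $n$. It has coordinates $(q_j,u_j)$, and $\sum y_jdx_j=\sum u_jdq_j$, so $U=T^*B$. The zero section $L$ is closed in $\Hb_n$. Over $U$ we have $\cP=\cO_U\otimes_{\cO(B)}\C[x_1,\dots,x_n]$. The bundle $\cO(1)$ has the frame $\Delta$, and $\cP^\vee$ is free over $\cP$ on the functional $\Delta^{-1}:f\mapsto\sum_ww(f/\Delta)$.

Using these frames, let $\cH$ act on $\cE|_U$ as follows. The $q_j$ and $x_{ij}$ act by multiplication, and $\alpha_j$ acts by $\partial_{u_j}$. For $s\le g$, the elements $\psi_{s,j}$ and $\psi_{s+g,j}$ act on the $s$-th factor $\Omega^\bullet$ by $dq_j\wedge$ and by contraction with $\partial_{u_j}$. Then $H^n_L(\Hb_n,\cE)$ is the free $\cH$-module on
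\[v=\frac{\Delta^{1-g}\otimes(du_0\wedge\dots\wedge du_{n-1})^{\otimes g}\otimes(\Delta^{-1})^{\otimes k}}{u_0\cdots u_{n-1}},\]
and we identify it with $\cH$. Each factor of $\fS_n^k$ acts on $v$ by the sign.

\begin{lemma}\label{lem dict}
\begin{enumerate}[(i)]
\item For $F=\sum_jf(x_j)$, the element $\alpha(F)$ acts as the Lie derivative along $f'(x)\partial_y$.
\item We have $\exp(-y_{ij})=\tau_{ij}$. Evaluation of the last factor $\cP^\vee$ at $1\in\cP$ induces the map of Lemma \ref{lem K}(iii).
\item Under \eqref{eq fact}, the $J$-component of the pullback of $f\in\cH$ is $\pm e^{-\kappa}\nabla_Jf$.
\item The Lie derivatives along $\partial_x$ and $-y\partial_x$ are $D$ and $\sF$. In particular, $\sF$ preserves $\cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
The field $f'(x)\partial_y$ induces $\sum F_j\partial_{u_j}$ on $U$ and preserves $\Delta$ and the $x_{ij}$. So (i) is \eqref{eq Taylor}. For (ii), note that $y_{ij}=\sum_ru_rx_{ij}^r$ and that $u_r$ acts as $-\partial/\partial\alpha_r$. The second assertion is the definition of $\Delta^{-1}$.

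The preimage of $U$ is the locus $e\ne0$ in $U'\times U''$. By (i) and \eqref{eq Taylor}, pullback intertwines each generator of $\cH$ with its image under $\nabla_J$. The change of coordinates $u\mapsto(u',u'')$ is linear with determinant $\pm e$. Thus $1/\prod u_j$ contributes a factor $e$, the frame of $\cO(1-g)$ contributes $e^{1-g}$, the forms contribute $e^{-g}$, and the functionals contribute $e^{-k}$. Additional terms in the forms vanish on $L$ and are killed by $1/\prod u_j$. Hence $v\mapsto\pm e^{-\kappa}v'\otimes v''$, which proves (iii).

In rank one, the Lie derivative along $y\partial_x$ is $y\partial_x+\sum_s(dy\wedge\iota_{\partial_x})_s$. Here $y$ acts as $-\partial_d$, while $\iota_{\partial_x}$ and $dy\wedge$ act on the $s$-th factor as $\partial_{\eta_s}$ and $\partial_{\eta_{s+g}}$. By (iii), the operator in rank $n$ is the sum of $n$ such operators, conjugated by $\Delta^\kappa$. This is $-\sF$. The case of $\partial_x$ is the same.
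\end{proof}

Set $A=H^{n-1}_{L\cap X}(X,\cE)$. The splitting $\Hb_n=X\times\C^2$ gives
\[\cH=A\otimes H^1_{\{\bar y=0\}}(\C^2,\cO)=A[q_0,\alpha_0],\]
where $q_0=n\bar x$, $\alpha_0=\partial_{\bar y}$ and $D=\partial_{\bar x}$. Each graded piece of $A$ is finite-dimensional. Let $N$ be the kernel of the natural map $A\to Q$, and put $\hat N=N[q_0,\alpha_0]$ and $\hat Q=Q[q_0,\alpha_0]$.

In the coordinates $(q_j,u_j)_{j\ge1}$ on $U\cap X$, the sets $L$ and $Z$ are given by $u=0$ and $q=0$. So the residue at the origin identifies
\[A^\vee:=H^{n-1}_{Z\cap U}(U\cap X,\cE^\vee)\]
with the graded dual of $A$. Let $\delta:A^\vee\to H^n_{Z\setminus U}(X,\cE^\vee)$ be the boundary map.

\begin{lemma}\label{lem surj}
The map $A\to Q$ is surjective, and $N^\perp=\ker\delta$.
\end{lemma}
\begin{proof}
Its transpose is the restriction $H^{n-1}_Z(X,\cE^\vee)\to A^\vee$, whose image is $\ker\delta$. As $Z$ is irreducible, $Z\setminus U$ has codimension at least $n$ in $X$. So this restriction is injective.
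\end{proof}

\subsection{Direct Images}
We call $(n,k)$ \emph{good} if every nonzero stalk of every $R^i\pi_*\cE_{n,k}$ at a closed point of $\Sym^n\C^2$ is Cohen--Macaulay of dimension $2(n-i)$. Let $\partial:Q\to H^{n-1}(X\setminus Z,\cE)$ be the restriction. In this subsection we assume that $n\geq2$ and that $(m,k)$ is good for all $m<n$.

\begin{proposition}\label{prop count}
There is a finite-dimensional $\fS_n^k$-module $C=C_{n,k}$ such that
\begin{enumerate}[(i)]
\item $(n,k)$ is good if $C=0$,
\item $\dim C+\dim\ker\partial=\dim H^{n-1}(X,\cE^\vee)$,
\item for $k\ge1$, the Frobenius character of $Q\oplus C$ is $\mathbb H_n(-1,1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $\cG^i=R^i\pi_*\cE$. The top direct image in rank $m$ is $\mathcal Q_m=Q_{m,k}\boxtimes\cO_{\C^2}$. For a partition $\lambda$ of $n$ with $r$ parts, push $\operatorname{Ind}\boxtimes_j\mathcal Q_{\lambda_j}$ forward along the finite addition map $\prod\Sym^{\lambda_j}\C^2\to\Sym^n\C^2$. Take invariants under the permutations of equal parts, with Koszul signs that include the cohomological degrees $\lambda_j-1$. Let $\cS^{n-r}$ be the sum of these sheaves over $\lambda$. It is Cohen--Macaulay of dimension $2r$, or zero.

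Over the open set of cycles with at least $r$ distinct points, $\cG^{n-r}$ is supported on those with exactly $r$. There \eqref{eq fact}, the K\"unneth formula and \'etale descent identify it with $\cS^{n-r}$. Off the small diagonal, $\cG^{n-r}$ is also Cohen--Macaulay of dimension $2r$, by \eqref{eq fact} and our assumption. The cycles with fewer than $r$ points form a set of dimension $2r-2$. So the identification extends to the complement of the small diagonal.

Now remove the center of mass, and let $i\le n-2$. The sheaf $\cS^i$ has depth $2(n-1-i)\ge2$ at $0\in X_0$. We therefore obtain an exact sequence
\[0\to T_i\to\cG^i\to\cS^i\to C_i\to0\]
with $T_i,C_i$ of finite length. Consider $E_2^{p,i}=H^p_{\{0\}}(\cG^i)\Rightarrow H_Z^{p+i}(X,\cE)$. Its only possibly nonzero terms are $E_2^{0,n-1}=Q$, $E_2^{0,i}=T_i$, $E_2^{1,i}=C_i$, and those with $p=2(n-1-i)\geq 2$. The latter have total degree at least $n$, with equality only for $(p,i)=(2,n-2)$. Hence all $T_i$ and $C_i$ survive. Since $H^j_Z(X,\cE)=0$ for $j<n-1$, they all vanish except possibly $C:=C_{n-2}$. This proves (i). Moreover,
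\[0\to C\to H_Z^{n-1}(X,\cE)\to\ker\partial\to0\]
is exact, and duality gives (ii).

For (iii), give $x,y$ the torus characters $z^{-2},w^{-2}$. Twist each $\Omega^1$ by $zw$ and $\cE$ by $(zw)^{(g-2)n}$. At the fixed point $\lambda$, a box contributes the cotangent characters $z^{-2a-2}w^{2l}$ and $z^{2a}w^{-2l-2}$, and the factor $-z^{-2a}w^{-2l}$ to the supercharacter of $\cO(1)$. In the localization formula, the contributions per box of $\cO(1)$ together with the denominator, and of each $\Omega^\bullet\otimes\cO(-1)$, are thus
\[\frac{z^2w^2}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\qquad\text{and}\qquad\frac{(z^{2a+1}-w^{2l+1})^2}{zw}.\]
Each $\cP^\vee$ contributes $\tilde H_\lambda(\mathbf X_i;z^2,w^2)$. Hence $\sum_m\chi(\Hb_m,\cE_{m,k})=\Omega$.

The alternating sum of the supercharacters of the $\cS^i$, $i\le n-2$, is by construction the rank $n$ part of the plethystic exponential of $\sum_{m<n}(-1)^{m-1}\chi(\mathcal Q_m)$. In the good ranks $m<n$, the same depth argument gives $\cG^i=\cS^i$ for all $i$. Writing $\operatorname{sch}$ for the Frobenius supercharacter, we conclude that
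\[\mathbb H_n=(z^2-1)(1-w^2)\frac{(-1)^{n-1}\operatorname{sch}(Q\oplus C)}{(1-z^{-2})(1-w^{-2})}=(-1)^nz^2w^2\operatorname{sch}(Q\oplus C).\]
A vector of total form degree $p$ has parity $p+(1-g)n$, and its exponent of $z$ is congruent to $p+gn$ modulo $2$. So it contributes $+1$ at $(z,w)=(-1,1)$.
\end{proof}

\begin{lemma}\label{lem boundary}
Let $f\in\cH$. Suppose that for all $n',n'',J$ the image of $\nabla_Jf$ in $(\hat Q'\otimes\hat Q'')/(\alpha_0'+\alpha_0'')$ is divisible by $e^\kappa$. Then $\partial$ kills the image of $f$ in $Q=\hat Q/(q_0,\alpha_0)$.
\end{lemma}
\begin{proof}
For $i\le n-2$, the group $H^p(X_0\setminus0,\cS^i)$ vanishes unless $p=0$ or $p=2(n-1-i)-1$. So the Leray edge map embeds $H^{n-1}(X\setminus Z,\cE)$ in
\begin{equation}\label{eq target}
H^1(X_0\setminus0,\cS^{n-2})\subset\bigoplus_{n',n'',J}Q'\otimes Q''\otimes H^1(\C^2\setminus0,\cO).
\end{equation}
Here $\C^2$ has the coordinates $x=\bar x'-\bar x''$ and $y=\bar y'-\bar y''$.

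The same edge map with supports, and with the center of mass retained, sends $\cH=H^n_L(\cE)$ to the sum of the spaces
\[Q'\otimes Q''\otimes H^1_{\{y=0\}}(\C^2\setminus0,\cO)[q_0,\alpha_0]=(\hat Q'\otimes\hat Q'')[x^{-1}].\]
On these spaces $e$ is $x^{n'n''}$ plus a nilpotent operator. By \'etale base change, the K\"unneth formula and Lemma \ref{lem dict}(iii), the components of the image of $f$ are $\pm e^{-\kappa}\nabla_Jf$. Modulo $(q_0,\alpha_0)$, they have no pole in $x$ by hypothesis, and so come from $H^1_{\{y=0\}}(\C^2,\cO)$. Their images in \eqref{eq target} vanish because $H^1(\C^2,\cO)=0$.
\end{proof}

\section{A Coherent Model for the Cohomology}\label{sec main}
We can now compare the two quotients of $\cH$.

\begin{theorem}\label{thm main}
For all $n,k\ge1$ and $d\in\Z$, we have $K_d=\hat N+(\alpha_0-d)$. Moreover, $(n,k)$ is good and $Q_{n,k}$ has Frobenius character $\mathbb H_n(-1,1)$.
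\end{theorem}
\begin{proof}
We use induction on $n$, for all $k$ simultaneously. For $n=1$, both $A=Q$ and $H^*(M)$ are the exterior algebra on the $\psi_{s,0}$. Fix $n\ge2$. Subscripts on $A,C,I,N,Q,\cE$ will now record only $k$.

The operator $y_{11}-\bar y$ comes from an endomorphism of $\cE|_X$, so it preserves $N$. Hence $\tau_{11}$ preserves $\hat N$, and by Lemma \ref{lem K}(ii) we may assume $d=0$. The ideal $K_0$ contains $\alpha_0$ and is stable under $D=n\,\partial/\partial q_0$. Thus $K_0=I[q_0]+(\alpha_0)$ for a graded subspace $I=I_k$ of $A$. Theorems \ref{thm Mellit} and \ref{thm gen} and Proposition \ref{prop count}(iii) give
\begin{equation}\label{eq dim}
\dim A/I=\dim Q+\dim C.
\end{equation}
It suffices to show that $N\subset I$. Indeed, Lemma \ref{lem surj} and \eqref{eq dim} then force $N=I$ and $C=0$. By Lemma \ref{lem surj}, the inclusion is equivalent to $\delta(I^\perp)=0$. We need three lemmata.

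\begin{lemma}\label{lem upper}
For $k\ge3$, we have $\dim\delta(I_k^\perp)\le\dim H^{n-1}(X,\cE_k^\vee)$.
\end{lemma}
\begin{proof}
Let $N^+\supset N$ be the preimage of $\ker\partial$ in $A$, and let $f\in I$. By Proposition \ref{prop Euler} and the induction hypothesis, the polar part in $x$ of $e^{-\kappa}\nabla_Jf\in(\hat Q'\otimes\hat Q'')[x^{-1}]$ vanishes at $(\alpha_0',\alpha_0'')=(m,-m)$ for every integer $m$. It is polynomial in these variables, so it vanishes modulo $\alpha_0'+\alpha_0''$. Lemma \ref{lem boundary} gives $I\subset N^+$. By Lemma \ref{lem surj} and \eqref{eq dim},
\[\dim\delta(I^\perp)=\dim\,(I+N)/I\le\dim N^+/I=\dim C+\dim\ker\partial.\]
Now apply Proposition \ref{prop count}(ii).
\end{proof}

\begin{lemma}\label{lem growth}
If $\cF$ is locally free on $X$, then $\dim H^{n-1}(X,\cF\otimes\cP^{\otimes l})=o((n!)^l)$ as $l\to\infty$.
\end{lemma}
\begin{proof}
Write $\cP=\cO(1)\oplus\cP'$, with $\cP'$ globally generated of rank $n!-1$. A globally generated bundle of rank $r$ on $X$ is a quotient of $\cO^{r+2n}$. The functor $H^{n-1}(X,-)$ is right exact on coherent sheaves, because $X_0$ is affine and the fibers of $\pi$ have dimension at most $n-1$. The dimension in question is therefore at most
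\[\sum_j\binom lj\big((n!-1)^{l-j}+2n\big)\dim H^{n-1}(X,\cF(j)).\]
By Serre vanishing, only those $j$ below a bound independent of $l$ contribute.
\end{proof}

\begin{lemma}\label{lem lower}
If $\delta(I_k^\perp)\ne0$, then $\dim\delta(I_{k+l}^\perp)\ge(n!)^l$ for all $l$.
\end{lemma}
\begin{proof}
The ideal $K_0$ is stable under all powers of $\tau_{ij'}\tau_{ij}^{-1}$, hence under the locally nilpotent logarithm $y_{ij}-y_{ij'}$. Let $V$ be the space of sections of $\cP|_X$ given by polynomials in the differences $x_j-x_{j'}$ and $y_j-y_{j'}$. It generates $\cP|_X$. By Lemmata \ref{lem K}(iii) and \ref{lem dict}(ii), contraction with any $\theta\in V^{\otimes l}$ maps $I_{k+l}$ into $I_k$. Dually, $\varphi\otimes\theta\in I_{k+l}^\perp$ for all $\varphi\in I_k^\perp$.

Suppose that $\delta\varphi\ne0$. It is a section of the $n$-th local cohomology sheaf of $\cE_k^\vee$ along $Z\setminus U$. It generates a subsheaf $\cO_W$, with $W$ a nonempty closed subscheme. Tensoring with $\cP^{\otimes l}$ preserves this inclusion, and $\delta(\varphi\otimes\theta)$ corresponds to $\theta|_W$. Evaluation at a point of $W$ maps these sections onto a space of dimension $(n!)^l$.
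\end{proof}

Since $\cE_{k+l}^\vee=\cE_k^\vee\otimes\cP^{\otimes l}$, the first two lemmata give $\dim\delta(I_{k+l}^\perp)=o((n!)^l)$. The third then yields $\delta(I_k^\perp)=0$ for every $k\ge1$.
\end{proof}

Let $\Delta_\mu$ be the product of the Vandermonde determinants of all blocks of $\fS_\mu$.

\begin{corollary}\label{cor mu}
Let $M$ be unitary of type $\mu$, with logarithms $\zeta$ of sum $d$. Then $H^*(M)\cong Q^{\fS_\mu}$, and
\[\ker\rho=\{f\in\cH^{\fS_\mu}\mid f\Delta_\mu\in\hat N\}+(q_0,\alpha_0-d).\]
\end{corollary}
\begin{proof}
The bundle over $Y$ of complete flags in all eigenspaces is contained in $Y_\zeta$. If $f\Delta_\mu\in\hat N$, this class vanishes on the bundle by Theorem \ref{thm main} and Lemma \ref{lem K}(i). Integration over the fibers gives $\rho(f)=0$. So the right hand side lies in $\ker\rho$.

Multiplication by $\Delta_\mu$ identifies invariant with anti-invariant polynomials, and $v$ is anti-invariant. Hence the quotient of $\cH^{\fS_\mu}$ by the right hand side is $Q^{\fS_\mu}$. It surjects onto $H^*(M)$ by Theorem \ref{thm gen}. The dimensions agree by Theorems \ref{thm Mellit} and \ref{thm main}.
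\end{proof}

\section{Examples}\label{sec ex}
\subsection{Higgs Bundles of Coprime Degree}\label{subsec coprime}
Let $k=1$ and $\mu=(n)$. Then $\cH_{n,1}^{\fS_n}=\cH_{n,0}$ is the algebra of the introduction. Multiplication by $\Delta$ is induced by the inclusion of the direct summand $\cO=(\cP^\vee)^{\fS_n}$. Therefore
\[H^*(M_{n,d})\cong\cH_{n,0}\big/\big(\hat N_{n,0}+(q_0,\alpha_0-d)\big)\cong H^{n-1}\big(X,\cO(1-g)\otimes(\Omega^\bullet)^{\otimes g}\big).\]

\subsection{Rank Two on the Sphere}
Let $n=2$ and $g=0$, with distinct eigenvalues at each puncture. Then $X=T^*\mathbb P^1$ and $\cP=\cO\oplus\cO(1)$. From $H^1(X,\cO(1-j))=\bigoplus_{r\ge0}H^1(\mathbb P^1,\cO(1-j+2r))$ we obtain
\[\dim Q=\sum_j\binom kj\Big\lfloor\frac{(j-1)^2}4\Big\rfloor.\]
For $k=3$ and $k=4$ this gives $1$ and $6$, the total Betti numbers of a point and of the smooth Fricke cubic surface.

\section{The Kernel of the Kirwan Map}\label{sec kernel}
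It remains to compute $\hat N$. Let $k\ge0$, and put
\[\nu_b=(b^2-1)(g-1)+k\binom b2.\]
Let $\cR=\cR_{n,k}$ be the smallest $\sF$-stable ideal of $\cH_{n,k}$ that contains the coefficients of all negative powers of $t$ in the series \eqref{eq R} with $2\le b\le n$, $r\ge0$, $m\in\Z$ and $bm-r\ge\nu_b$. For $n=1$ both $\cR$ and $\hat N$ vanish, so let $n\ge2$.

By Lemma \ref{lem surj}, $N^\perp$ consists of the classes without poles along $Z\setminus U$. We will test for such poles on Lagrangian slices. Put $\hat Z=Z\times\C^2$ and $W=\hat Z\setminus U$.

\begin{definition}
For $2\le b\le n$, let $\Lambda_b$ be the family of subschemes
\[xy=\varepsilon,\qquad\sum_{j=0}^{n-b}a_jx^{n-b-j}+\sum_{j=1}^{b}a_{n-b+j}\,y^j=0,\]
where $a_0=1$, $a_n=(-1)^n$ and $(\varepsilon,a_1,\dots,a_{n-1})\in\C^n$.
\end{definition}

The family is finite with fibers of length $n$, hence flat. The characteristic polynomial of $x$ is
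\begin{equation}\label{eq charpoly}
\sum\nolimits_{j=0}^na_j\,\varepsilon^{\max(0,\,j-n+b)}x^{n-j},
\end{equation}
and there is a similar formula for $y$. Thus $\varepsilon=\frac1n\sum x_jy_j$ and all $a_j$ are restrictions of functions on $\Sym^n\C^2$. In particular, $\Lambda_b\cong\C^n$ is a closed subvariety of $\Hb_n$.

Put $c_n=x_1\cdots x_n$. The part $\Lambda_b^\circ=\{\varepsilon\ne0\}$ lies in $U$. It is the \'etale cover $\varepsilon^b=c_n$ of $\{c_n\ne0\}\subset B$, and on it
\begin{equation}\label{eq graph}
\sum u_jdq_j=\varepsilon\,d\log c_n=d(b\varepsilon).
\end{equation}
So $\Lambda_b$ is Lagrangian. The intersection $\Lambda_b\cap W$ consists of the punctual members with $\varepsilon=0$. For $b<n$, it is the single point $(xy,\,x^{n-b}+(-1)^ny^b)$. For $b=n$, it consists of the points $(x,(y-y_0)^n)$ with $y_0^n=1$.

\begin{lemma}\label{lem components}
Every component of $W$ of codimension $n$ in $\Hb_n$ meets some $\Lambda_b$.
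\end{lemma}
\begin{proof}
By \cite{Bri,Iar}, the ideals in $Z$ of order $o$ with Hilbert function $(t_j)$ form an irreducible variety of dimension $n-\sum_{j\ge o}\binom{t_{j-1}-t_j+1}2$. The jumps $t_{j-1}-t_j$ in this sum are nonnegative and add up to $o$. So for $o\ge2$ the dimension is at most $n-2$. Equality holds exactly for $(1,2^{b-1},1^{n-2b+1})$ with $2\le b\le n/2$, where exponents denote repetition. This is the Hilbert function of the point $\Lambda_b\cap W$. The ideals of order one in $Z\setminus U$ form an affine space of dimension $n-2$, which contains $(x,y^n)$. A translate of this point lies on $\Lambda_n$.
\end{proof}

Let $\mathcal N$ be the normal bundle of $\Lambda=\Lambda_b$, so that $\det\mathcal N$ is the canonical bundle of $\Lambda$. Sections of $\det\mathcal N\otimes\cE|_\Lambda$ are elements of $H^n_\Lambda(\Hb_n,\cE)$. The inclusions $\det\mathcal N^\vee\subset\Omega^n|_\Lambda$ and $\cO(-1)\subset\cP^\vee$ define a line subbundle
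\[(\det\mathcal N\otimes\cO(1))^{1-g}\otimes\cO(-k)\ \subset\ \det\mathcal N\otimes\cE|_\Lambda.\]
A general member of $\{\varepsilon=0\}$ is reduced, with $b$ points on the $y$-axis. So $\Delta$ vanishes along this divisor to order $\binom b2$. By \eqref{eq charpoly}, $dq=dq_0\wedge\dots\wedge dq_{n-1}$ vanishes there to order $\binom b2+b-1$. These orders add up to $b^2-1$. Consequently
\[\sigma_b=\varepsilon^{\nu_b}(dq\otimes\Delta)^{1-g}\otimes\Delta^{-k}\]
is a nowhere vanishing section of the line subbundle on all of $\Lambda$.

We have $H^{n-1}_{\hat Z\cap U}(U,\cE^\vee)=A^\vee[\bar x,\bar y]$. For $\varphi$ in this space and $\sigma\in H^n_\Lambda(\Hb_n,\cE)$, define
\[[\varphi,\sigma]=\sum_{P\in\Lambda\cap W}\operatorname{Res}_P(\delta\varphi\cup\sigma),\]
using the symplectic volume form. Further, set
\[\Phi_{b,m,r}=c_n^m\Big(\int_\Sigma(\mathbf c_n/c_n)^{1/b}\Big)^r\in\cH[c_n^{-1}].\]
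Since $c_n$ is monic in $\bar x$, we can expand $\Phi_{b,m,r}=\sum_j\Phi_j\bar x^j$ in $A[\alpha_0]((\bar x^{-1}))$. Then
\begin{equation}\label{eq shift}
R_{b,m,r}(t)=\sum\nolimits_j\Phi_j\,(t+\bar x)^j.
\end{equation}
So the negative coefficients of $R_{b,m,r}$ and the $\Phi_j$ with $j<0$ span the same $\C[\bar x]$-module.

\begin{lemma}\label{lem residue}
Let $\varphi_0\in A^\vee$ and $i,j,p\ge0$. Up to a nonzero constant, $[\varphi_0\bar x^i\bar y^j,\varepsilon^p\sigma_b]$ is the value of $\varphi_0$ on the coefficient of $\bar x^{-i-1}\alpha_0^j$ in
\[\sum_{bm-r=\nu_b+p}\frac{(-b)^r}{r!}\,\Phi_{b,m,r}.\]
Only finitely many $r$ contribute.
\end{lemma}
\begin{proof}
Put $\varphi=\varphi_0\bar x^i\bar y^j$ and $\Gamma=\Lambda^\circ\cap\hat Z=\{\varepsilon^b=\bar x^n\ne0\}$. Contracting $\varphi|_{\Lambda^\circ}$ with $\varepsilon^p\sigma_b$ gives a class in $H^{n-1}_\Gamma(\Lambda^\circ,\Omega^n_\Lambda)$. By the projection formula, the bracket is the sum of the residues of its boundary at the points of $\Lambda\cap W$. By transitivity of residues \cite{Har}, we may first take the residue along $\Gamma$ at fixed $\bar x$. This gives a one-form on $\Gamma$, whose residues at the punctures over $\bar x=0$ are then added. As $\Gamma$ is the preimage of the small diagonal of $B$, we may sum over the sheets of $\Lambda^\circ\to\{c_n\ne0\}$ before taking either residue.

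By \eqref{eq graph}, each sheet is a graph $u_l=F_l$ with $F=b\varepsilon$. There $\varepsilon^{-\nu_b}\sigma_b$ arises from $v$ by replacing $u_l$ with $u_l-F_l$, both in the denominator and in the forms. Since $\varphi$ is polynomial in $u$, Taylor's formula and \eqref{eq Taylor} show that the contraction equals the residue in $u$ of the product of $\varphi$ with
\[\varepsilon^{\nu_b+p}\exp(-b\,\alpha(\varepsilon))\,v,\]
in which only finitely many terms contribute. The homomorphism $F\mapsto\mathbf F$ extends uniquely to the \'etale cover, so $\alpha(\varepsilon)=\varepsilon\int_\Sigma(\mathbf c_n/c_n)^{1/b}$. Summing over the sheets retains exactly the powers $\varepsilon^{\nu_b+p+r}=c_n^m$ with $m$ integral.

Finally, the residues in $u$ and along the diagonal give the pairing of $A^\vee$ with $A$, times the pairing of $\C[\bar y]$ with $\C[\alpha_0]$. The residue at $\bar x=0$ extracts the stated coefficient.
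\end{proof}

For a polynomial $f(x,y)$, the function $F=\sum f(x_j,y_j)$ on $\Hb_n$ has a Hamiltonian vector field $V_F$, which is induced from the plane. Let $\cD$ be the algebra of operators on $\cE$ generated by the $x_{ij}$ and $y_{ij}$ and, for all such $F$, by multiplication with $F$, the Lie derivative along $V_F$, and the operators $dF\wedge$ and $\iota_{V_F}$ on each factor $\Omega^\bullet$.

\begin{lemma}\label{lem detect}
If $\varphi\in A^\vee[\bar x,\bar y]$ and $[\varphi,\cD\sigma_b]=0$ for all $b$, then $\delta\varphi=0$.
\end{lemma}
\begin{proof}
The support of $\delta\varphi$ is a union of components of $W$ of codimension $n$, since $n$-th local cohomology vanishes along sets of larger codimension. By Lemma \ref{lem components}, it suffices to show that its germ at each $P\in\Lambda_b\cap W$ vanishes. These finitely many points have distinct values of $\bar y$. Multiplying by polynomials in $\bar y$, we see that the single functional $\ell=\operatorname{Res}_P(\delta\varphi\cup-)$ vanishes on $\cD\sigma_b$.

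We claim that $\ell$ vanishes on the whole stalk $E$ at $P$ of the $n$-th local cohomology sheaf of $\cE$ along $\Lambda$. Let $E_j\subset E$ be the part killed by the $(j+1)$-st power of the ideal of $\Lambda$. It is finitely generated, $\ell|_{E_j}$ is continuous for the adic topology at $P$, and $E_j/E_{j-1}$ is the stalk of $\Sym^j\mathcal N\otimes\det\mathcal N\otimes\cE|_\Lambda$.

The functions $\sum f(x_j,y_j)$ generate $\cO(\Sym^n\C^2)$. So we can choose $F^1,\dots,F^n$ among them that are local coordinates on $\Lambda$ centered at $P$. Since $\Lambda$ is Lagrangian, the $V_{F^i}$ give a basis of $\mathcal N_P$. The operators $\iota_{V_{F^i}}$ and $dF^i\wedge$ therefore generate the fiber of $\Omega^\bullet$ from $\det\mathcal N_P^\vee$. The $x_j,y_j$ generate the fiber of $\cP^\vee$ from $\cO(-1)$, as Haiman's pairing is perfect. The Lie derivatives along the $V_{F^i}$ act on $\bigoplus E_j/E_{j-1}$ by multiplication with this basis of $\mathcal N$. By Nakayama's lemma, $\cD\sigma_b\cap E_j$ generates the completion of $E_j$ over $\C[[F^1,\dots,F^n]]$. Being a $\C[F^1,\dots,F^n]$-module, it is dense, and the claim follows.

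Let $h_1,\dots,h_n$ be local equations of $\Lambda$. As $P$ is isolated in $\Lambda\cap W$, we can extend them to a system of parameters by functions $f_1,\dots,f_n$ that vanish on $W$. The $n$-th local cohomology along $W$ embeds in that along $\{f=0\}$. So the germ of $\delta\varphi$ is represented by an element of $\cE^\vee_P/(f_1^p,\dots,f_n^p)$ for some $p$. The residue pairing over each Artinian complete intersection $\cO_P/(f_i^p,h_i^j)$ is perfect. Our element therefore vanishes modulo $(h_1^j,\dots,h_n^j)$ for every $j$. It is zero by Krull's intersection theorem.
\end{proof}

\begin{theorem}\label{thm presentation}
For all $n\ge1$ and $k\ge0$, we have $\hat N=\cR_{n,k}$. Consequently, if $M$ is a generic unitary character variety of type $\mu$, with logarithms of sum $d$, the Kirwan map induces a ring isomorphism
\[H^*(M)\cong\cH^{\fS_\mu}\big/\big(\{f\mid f\Delta_\mu\in\cR_{n,k}\}+(q_0,\alpha_0-d)\big).\]
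For coprime $n$ and $d$, it induces $H^*(M_{n,d})\cong\cH_{n,0}/(\cR_{n,0}+(q_0,\alpha_0-d))$.
\end{theorem}
\begin{proof}
The algebra $\cD$ contains the Weyl algebra $\mathcal W$ generated by $\bar x,\bar y,\partial_{\bar x},\partial_{\bar y}$. Taking commutators with these four operators shows that $\cD=\cD_0\otimes\mathcal W$, where $\cD_0$ consists of global differential operators on $\cE|_X$. They commute with $A\to Q$. Hence $\hat N$ is a $\cD$-submodule of $\cH$, and in particular an $\sF$-stable ideal.

Let $\varphi_0\in N^\perp$. Then $\delta\varphi_0=0$, so all brackets in Lemma \ref{lem residue} vanish. The terms with different $r$ have different weights under the scaling of $y$, which preserves $N$. So the negative coefficients of each $\Phi_{b,m,r}$ with $bm-r\ge\nu_b$ lie in $\hat N$. By \eqref{eq shift}, $\cR\subset\hat N$.

For the converse, note that the generators of $\cD$ attached to $f=x^j$ act as multiplications in $\cH$, by \eqref{eq Taylor} and Lemma \ref{lem dict}(i). The commutator with $-\sF$ replaces $f$ by $y\partial_xf$, and $x_{ij}$ by $y_{ij}$. Hence $\cR$ is $\cD$-stable. It follows that $\cR=N'[q_0,\alpha_0]$ for a graded $\cD_0$-stable subspace $N'\subset N$.

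Residues vanish on Lie derivatives of top forms, and Hamiltonian fields preserve the volume form. So the operators of $\cD$ can be moved across our pairings by transposition. Their transposes preserve $N'^\perp[\bar x,\bar y]$. By Lemma \ref{lem residue} and \eqref{eq shift}, this space pairs to zero with every $\sigma_b$, and therefore with every $\cD\sigma_b$. Lemmata \ref{lem detect} and \ref{lem surj} give $N'^\perp\subset N^\perp$. As the graded pieces of $A$ are finite-dimensional, $N'=N$.

The presentations now follow from Corollary \ref{cor mu} and Section \ref{subsec coprime}.
\end{proof}

\begin{example}
We return to Example \ref{ex intro}, where $n=g=2$, $k=0$ and $\nu_2=3$. Write the Chern roots as $\xi'\pm\xi$, with $\xi=x+\sum\eta_s\gamma_s+a\omega$ and $\xi'=\sum\eta_s'\gamma_s+a'\omega$. Put $\theta_s=\eta_s\eta_{s+2}$ and $\theta=\theta_1+\theta_2$. Newstead's classes are then
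\[\alpha=-4(xa+\theta),\qquad\beta=4x^2,\qquad\gamma=8x^2\theta.\]
For $s=1,2$, the coefficient of $t^{-1}a'\eta_s'\eta'_{s+2}$ in $R_{2,3,3}(t)$ is $6x^2(xa+\theta-\theta_s)$. The $\eta'_s$ generate the tensor factor coming from the Jacobian, and $a'=d/2\ne0$. So both coefficients vanish on $M_{2,1}$. Their sum is $-\frac34(\alpha\beta+\gamma)$, which recovers the relation of Hausel and Thaddeus.
\end{example}

\end{document}
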